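\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\Fbar{\overline{\mathbb F}_p}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Rational curves and Hermitian forms]{Rational curves and Hermitian forms in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every odd characteristic $p$, we construct a smooth projective family of surfaces over a curve such that every fiber over $\Fbar$ is unirational, whereas the geometric generic fiber contains only finitely many rational curves.
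Thus, neither unirationality nor uniruledness is detected by specialization to finite fields.
We also prove that both properties are undecidable for varieties of dimension four over $\Fbar$.
The two results come from a criterion for a class of Artin--Schreier coverings of affine space:
such a covering is unirational if certain Hermitian forms over the skew field generated by Frobenius have a common zero, and it contains no rational curve otherwise.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ of dimension $n$ over an algebraically closed field is \textit{unirational} if it is dominated by $\P^n$, and \textit{uniruled} if it is dominated by $\P^1\times X'$ with $\dim X'=n-1$.
How these properties can be recognized depends on the characteristic.
\begin{enumerate}
\item In characteristic $0$, uniruledness is constant in smooth projective families; see \cite[Section IV.1]{Kollar}.
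For surfaces, both properties can be read off from the irregularity and the plurigenera.

\item In characteristic $p>0$, rational curves can move on surfaces of general type.
Ito, Ito, and Liedtke showed that such curves have a singularity of $\delta$-invariant at least $(p-1)/2$ \cite{IIL}.
Shioda proved that unirational surfaces are supersingular \cite{Shioda74} and conjectured the converse for simply connected surfaces \cite{Shioda77}.
Church disproved this conjecture \cite{Church}, while Zou confirmed it for K3 surfaces of Artin invariant at most $9$ \cite{Zou}.
\end{enumerate}
One would like to know whether some other test for unirationality exists in characteristic $p$.
We study two weak forms of this question: whether the specializations of a variety to finite fields determine the answer, and whether an algorithm does.

We use the following terminology over an algebraically closed field $k$.
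\begin{enumerate}
\item An integral variety $X$ is \textit{purely inseparably unirational} if $k(X)$ has a finite purely inseparable extension that is purely transcendental over $k$.
\item A variety $X$, possibly not proper, \textit{contains a rational curve} if there is a non-constant rational map $\P^1\dashrightarrow X$.
\end{enumerate}

Our main result for surfaces is the following.

\begin{thm}\label{Main1}
Let $p\geq3$.
There exist a smooth connected curve $B$ over $\Fbar$ and a smooth projective family of connected surfaces $\mathscr X\to B$ with the following properties:
\begin{enumerate}
\item For \textit{every} closed point $b\in B$, the surface $\mathscr X_b$ is purely inseparably unirational.
\item The geometric generic fiber contains only finitely many rational curves. In particular, it is not uniruled.
\end{enumerate}
\end{thm}

The family is given by two explicit Artin--Schreier equations; see \eqref{Family}.
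Following \cite{IIL}, we call a rational curve on a surface \textit{topologically non-rigid} if it belongs to a flat family of rational curves, over an integral base, that dominates the surface.

\begin{cor}\label{Unbounded}
Fix a relative polarization of $\mathscr X\to B$.
Every closed fiber contains a topologically non-rigid rational curve.
But, for each $d$, only finitely many closed fibers contain one of degree at most $d$.
\end{cor}

\begin{rem}
In a smooth projective family, the uniruled fibers lie over a countable union of closed subsets of the base \cite[Theorem IV.1.8.2]{Kollar}.
Theorem \ref{Main1} realizes the extreme case in which this union contains all closed points and misses the generic point.
We know of no earlier example of this kind.
It follows that unirationality of surfaces is not equivalent to any condition that passes from the closed fibers of a family to its geometric generic fiber.
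\end{rem}

We now turn to higher dimensions.

\begin{thm}\label{Main2}
Let $p\geq3$.
There is an algorithm that attaches to each finite system $\Sigma$ of polynomial equations over $\F_p(T)$ a smooth integral affine variety $Y_\Sigma$ of dimension \textit{four} over $\Fbar$ such that:
\begin{enumerate}
\item If $\Sigma$ has a solution in $\F_p(T)$, then $Y_\Sigma$ is purely inseparably unirational.
\item Otherwise, $Y_\Sigma$ contains no rational curve.
\end{enumerate}
Consequently, unirationality, rational connectedness, and uniruledness are undecidable for fourfolds over $\Fbar$.
\end{thm}

\begin{rem}
The main point of Theorem \ref{Main2} is the dimension.
The unknowns of $\Sigma$ do not become coordinates on $Y_\Sigma$.
They are stored in a single element of a division algebra whose degree grows with $\Sigma$.
\end{rem}

\begin{rem}
Both theorems follow from Theorem \ref{Criterion}, which concerns coverings of $\A^n$ defined by $\F_p$-quadratic forms.
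Such coverings were studied by van der Geer and van der Vlugt for $n=1$ \cite{GV}, and by Takeuchi in general \cite{Takeuchi}.
Church obstructs rational curves by combining differentials with descent along partial Frobenius maps.
Our obstruction is related in spirit, but we allow all additive coordinate changes of the perfection of $\A^n$, and we obtain a necessary and sufficient condition.
The choice of the family in Theorem \ref{Main1} is modeled on the classical fact that a simple abelian surface with quaternionic multiplication splits at all primes of good reduction; see \cite{MP}.
\end{rem}

\begin{rem}
We do not treat $p=2$, and we do not construct smooth compactifications of the $Y_\Sigma$.
We also leave open the decision problem in dimensions two and three, as well as the unirationality of supersingular K3 surfaces of Artin invariant $10$.
\end{rem}

The plan of the article is as follows.
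Section \ref{Sec:Forms} introduces the coverings and shows that isotropic vectors make them unirational.
Section \ref{Sec:Bases} provides reduced bases for Frobenius modules of rational functions.
Sections \ref{Sec:Binary} and \ref{Sec:Four} construct the Hermitian forms used for Theorems \ref{Main1} and \ref{Main2}, respectively.
Section \ref{Sec:Key} shows how a rational curve produces an isotropic vector.
The main theorems are deduced in Section \ref{Sec:Proofs}, and Section \ref{Sec:Examples} contains two examples.

\section{Hermitian forms and Artin--Schreier coverings}\label{Sec:Forms}

Throughout, $k$ is an algebraically closed field of characteristic $p\geq3$.

\subsection{The Frobenius ring}
Let $R:=k[F,F^{-1}]$ be the twisted Laurent polynomial ring with $Fa=a^pF$ for $a\in k$.
It is a left and right principal ideal domain.
We denote its skew field of fractions by $D$.
For $0\neq A\in R$, let $\deg A$ be the largest exponent of $F$ in $A$, and put $|A|:=p^{\deg A}$.
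This extends to a non-archimedean absolute value on $D$.

Ore's adjoint is the anti-involution $*$ of $D$ with $a^*=a$ for $a\in k$ and $F^*=F^{-1}$; see \cite[Chapter 1]{Goss}.
The exponents occurring in an element $A=A^*$ of $R$ are symmetric about $0$. Hence
\begin{equation}\label{Discrete}
A\in R,\quad A=A^*,\quad |A|<1\quad\Longrightarrow\quad A=0.
\end{equation}
For a matrix $M$ over $D$, let $M^*$ be the transpose with $*$ applied to the entries.
We call $M$ \textit{Hermitian} if $M^*=M$.
We regard $D^n$ as a right vector space of columns.

\subsection{The coverings}
The ring $R$ acts on every perfect $k$-algebra $\Lambda$ by $Ff=f^p$.
Put $\wp(z):=z^p-z$, and write $f\equiv g$ if $f-g\in\wp(\Lambda)$.
We have $f^p\equiv f$, and $a\equiv0$ for $a\in k$.
It follows that $u\cdot Mv\equiv(M^*u)\cdot v$ for a matrix $M$ over $R$ and vectors $u,v$ over $\Lambda$, where the dot is the standard bilinear product.

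Write a Hermitian matrix $M\in\Mat_n(R)$ as $M=M_++M_0+M_+^*$, where $M_+$ involves only positive powers of $F$, and $M_0\in\Mat_n(k)$ is symmetric.
We put
\[ \Phi_M(x):=x\cdot M_+x+\tfrac12\,x\cdot M_0x\ \in k[x_1,\dots,x_n]. \]
Then $\Phi_M(x)\equiv\frac12\,x\cdot Mx$.
Thus, for a matrix $C$ over $R$ and vectors $w,c$ over $\Lambda$,
\begin{equation}\label{Change}
\Phi_M(Cw+c)\equiv\Phi_{C^*MC}(w)+w\cdot C^*Mc+\Phi_M(c).
\end{equation}

\begin{defn}
For Hermitian matrices $M_1,\dots,M_r\in\Mat_n(R)$, let $Y(M_1,\dots,M_r)$ be the finite \'etale covering of $\A^n$ defined by
\[ z_l^p-z_l=\Phi_{M_l}(x)\qquad(1\leq l\leq r). \]
\end{defn}

\begin{prop}\label{Unirational}
Put $Y:=Y(M_1,\dots,M_r)$.
\begin{enumerate}
\item If the $M_l$ are linearly independent over $\F_p$, then $Y$ is integral.
\item Assume that there is $P\in D^n$ such that $P^*M_lP=0$ for all $l$ and the vectors $M_lP$ are linearly independent over $\F_p$.
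Then $Y$ is purely inseparably unirational.
\end{enumerate}
\end{prop}

\begin{proof}
(i) If $\Phi_M(x)\equiv0$, then \eqref{Change} gives $x\cdot Mc\equiv0$ for all $c\in k^n$.
A non-zero linear form is not in the image of $\wp$, so $M=0$.
The assertion follows from Artin--Schreier theory.

(ii) After multiplying $P$ on the right by an element of $D^\times$, we may assume that it generates $PD\cap R^n$.
Then it is the first column of a matrix $(P,P')\in\mathrm{GL}_n(R)$.
The substitution $x=Pw+P'\lambda$, with $\lambda=(\lambda_1,\dots,\lambda_{n-1})$, is an automorphism of the perfection of $\A^n$.
By \eqref{Change}, the perfection of $Y$ is given by
\[ z_l^p-z_l=a_lw+b_l,\qquad a_l:=P^*M_lP'\lambda,\quad b_l:=\Phi_{M_l}(P'\lambda). \]
The elements $a_l,b_l$ lie in the perfect closure $\kappa$ of $k(\lambda)$.
The $a_l$ are linearly independent over $\F_p$.
Indeed, a relation would give a non-trivial combination $M$ of the $M_l$ with $P^*M(P,P')=0$, that is, $MP=0$.

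Over $\kappa$, these equations define a torsor under the group $\{z_l^p-z_l=a_lw\}$.
This group is smooth, unipotent, and one-dimensional, and it is geometrically connected because the $a_l$ are independent.
Since $\kappa$ is perfect, the group is $\mathbb G_a$ and the torsor is trivial.
Hence the perfect closure of $k(Y)$ is that of a rational function field $k(\lambda,t)$.
For large $a$, the field $k(\lambda,t)^{1/p^a}$ is the required extension of $k(Y)$.
\end{proof}

\section{Reduced bases of Frobenius modules}\label{Sec:Bases}

Let $L:=k(t)$, let $\Lambda$ be its perfect closure, and write $f':=df/dt$ for $f\in L$.
We identify a point $v\in\P^1(k)$ with its normalized valuation, extended to $\Lambda$.
For $f\in\Lambda$, put
\[ m_v(f):=\max\{0,-v(f)\},\qquad h(f):=\sum_v m_v(f). \]
We have $m_v(f+g)\leq\max\{m_v(f),m_v(g)\}$ and $m_v(Af)=|A|\,m_v(f)$ for $A\in R$.
Also, $h(f)=0$ if and only if $f\in k$.
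In particular, $\Lambda/k$ is a torsion free $R$-module.
The next lemma adapts Mahler's reduction theory \cite{Mahler} to this module.

\begin{lem}\label{Basis}
Let $V\subset\Lambda/k$ be a non-zero $R$-submodule generated by $n$ elements.
There are $w_1,\dots,w_\rho\in L$ with $\rho\leq n$ whose classes form a basis of $V$, such that:
\begin{enumerate}
\item $w_1',\dots,w_\rho'$ are linearly independent over $k$.
\item With $W:=\sum_bh(w_b)$, we have $h(\sum_bA_bw_b)\geq|A_\rho|\,W/n^2$ for all $A_b\in R$.
\end{enumerate}
\end{lem}

\begin{proof}
The module $V$ is free of some rank $\rho\leq n$.
Extend $h$ to $V_D:=D\otimes_RV$ by $h(Af)=|A|h(f)$.
Let $\|f\|$ be the infimum of $\max_ih(f_i)$ over all finite decompositions $f=\sum f_i$ in $V_D$.
This function is ultrametric, and $\|Af\|=|A|\,\|f\|$.
If a decomposition has more than $\rho$ terms, then after renumbering there is a relation $\sum a_if_i=0$ with $a_1=1$ and $|a_i|\leq1$.
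Then $f=\sum_{i\geq2}(1-a_i)f_i$ is a shorter decomposition, and $h((1-a_i)f_i)\leq h(f_i)$. Hence
\begin{equation}\label{Norms}
\|f\|\leq h(f)\leq\rho\,\|f\|.
\end{equation}

Vectors whose norms lie in distinct cosets of $p^{\Z}$ are linearly independent, so the non-zero norms lie in finitely many cosets.
Non-constant elements of $L$ have norm at least $1/\rho$.
Moreover, applying a power of $F$ to any basis gives a basis represented in $L$.
Thus, among the bases represented in $L$, there is one for which $\prod_b\|w_b\|$ is minimal.
We order it so that $\|w_\rho\|$ is largest.

(i) If $\sum c_bw_b'=0$ is a non-trivial relation, then $\sum c_bw_b=u^p$ with $u\in L$.
Among the $w_b$ with $c_b\neq0$, replace one of largest norm by $u$.
This decreases the product, a contradiction.

(ii) We claim that $\|\sum A_bw_b\|$ equals $\mu:=\max_b|A_b|\,\|w_b\|$.
Suppose it is smaller.
Let $I$ be the set of indices attaining $\mu$, and let $a_bF^{d_b}$ be the leading term of $A_b$.
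Then $\|\sum_{b\in I}a_bF^{d_b}w_b\|<\mu$.
Choose $c\in I$ with $d_c$ minimal.
The element $F^{-d_c}\sum_{b\in I}a_bF^{d_b}w_b$ lies in $L$, has norm less than $\|w_c\|$, and can replace $w_c$ in the basis.
This contradiction proves the claim.
Since $W\leq\rho^2\|w_\rho\|$ by \eqref{Norms}, we obtain (ii).
\end{proof}

\section{A family of binary Hermitian forms}\label{Sec:Binary}

For $s\in k$, put
\begin{equation}\label{Data}
J:=F^3+sF+F^{-1}s+F^{-3},\qquad\theta:=J^2,\qquad H:=\diag(1,-(\theta+1)).
\end{equation}
Then $J^*=J$.
Fix $\omega\in\F_{p^2}^\times$ with $\omega^p=-\omega$.
Then $\eta:=\omega^2$ is a non-square in $\F_p$, and $J\omega=-\omega J$.
In this section, we prove the following.

\begin{prop}\label{Binary}
There is a non-zero $P\in D^2$ with $P^*\theta^iHP=0$ for all $i\geq0$ if and only if $s\in\Fbar$.
\end{prop}

We start with the centralizer of $J$.

\begin{lem}\label{Centralizer}
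Assume that $s$ is transcendental over $\F_p$.
Then the centralizer $Z$ of $J$ in $D$ is a commutative field of odd degree over $\F_p(J)$, and $*$ is the identity on $Z$.
\end{lem}

\begin{proof}
First, we show that non-zero elements of $Z\cap R$ have non-negative degree.
Choose a real valuation $\mathrm{val}$ on $k$ with $\mathrm{val}(s)=-1$.
To $0\neq c=\sum c_iF^i\in R$, attach the function
\[ \psi_c\colon\mathbb R\to\mathbb R,\qquad\psi_c(r):=\max_i\,\bigl(p^ir-\mathrm{val}(c_i)\bigr). \]
We have $\psi_{cd}=\psi_c\circ\psi_d$.
Indeed, for all but finitely many $r$, both maxima on the right are attained only once, so the corresponding term of $cd$ cannot cancel.
The equality extends to all $r$ by continuity.
Since $\psi_J(r)\geq\max\{pr+1,\,p^{-3}r\}>r$, the function $\psi_J$ has no fixed point.
If $\deg c<0$, then $\psi_c$ is a contraction and has exactly one fixed point.
So it cannot commute with $\psi_J$, and $c\notin Z$.

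Next, let $\Gamma_d$ be the $\F_p$-space consisting of $0$ and the leading coefficients of the elements of $Z\cap R$ of degree $d$.
Comparing leading terms in $cJ=Jc$ gives $\Gamma_d\subset\F_{p^3}$.
We have $\Gamma_d\subset\Gamma_{d+3}$, and $\Gamma_d=0$ for $d<0$.
Induction on the degree shows that $Z\cap R$ is a free $\F_p[J]$-module of rank
\[ \dim\Gamma_{3d}+\dim\Gamma_{3d+1}+\dim\Gamma_{3d+2}\qquad(d\gg0). \]
For $d\gg0$, the space $\Gamma_{3d}$ is a subfield of $\F_{p^3}$.
If $Z\cap R$ has an element of degree prime to $3$, then multiplication by it shows that the three dimensions agree.
Otherwise, the last two vanish.
Hence the rank is $1$, $3$, or $9$.

Now let $c\in Z$.
The left $R$-module $(R+Rc)/R$ is cyclic and torsion, so it has finite dimension over $k$.
Since $F$ acts bijectively on it, it has a basis fixed by $F$.
Thus, its endomorphism ring is a matrix ring over $\F_p$.
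Right multiplication by $J$ is an endomorphism, so $c\,a(J)\in R$ for some non-zero polynomial $a$ over $\F_p$.
It follows that the skew field $Z$ has dimension $1$, $3$, or $9$ over $\F_p(J)$.

If $0\neq c\in Z$ satisfied $c^*=-c$, then the subfield $\F_p(J,c)$ would have an automorphism of order two over $\F_p(J)$, and hence even degree.
This is impossible.
So the anti-automorphism $*$ is the identity on $Z$, and $Z$ is commutative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Binary}]
Assume that $s\in\F_{p^e}$ with $e$ even.
Then $\delta:=F^e-F^{-e}$ commutes with $J$ and $\omega$, and $\delta^*=-\delta$.
The skew field generated by $\F_{p^e}$ and $F$ is finite over its central subfield $\F_p(\delta^2)$.
Hence $E:=\F_p(\delta^2,\theta)$ is a global function field.
Its elements are fixed by $*$ and commute with $\delta$, $\omega$, and $J$.
The three elements $\delta\omega$, $\delta J$, $\omega J$ change sign under $*$ and anticommute pairwise.
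Therefore, for $\alpha_i\in E$ and
\[ A:=\alpha_0+\alpha_1\delta\omega+\alpha_2\delta J+\alpha_3\omega J, \]
we have
\[ A^*A=\alpha_0^2-\eta\delta^2\alpha_1^2-\theta\delta^2\alpha_2^2+\eta\theta\alpha_3^2. \]
Over a global function field, every quadratic form in five variables is isotropic, so a non-degenerate form in four variables represents every non-zero element; see \cite[Chapter VI]{Lam}.
We may thus choose $A$ with $A^*A=\theta+1$.
Since $A$ commutes with $\theta$, the column $P=(A,1)$ has the required property.

Now assume that $s$ is transcendental and that $P$ exists.
The span of $P$ and $\theta P$ is totally isotropic for the non-degenerate binary form $H$, so it is a line.
The second coordinate of $P$ is non-zero, and we normalize $P=(A,1)$.
Then $\theta P=P\theta$.
Thus, $A$ commutes with $J^2$, and $A^*A=\theta+1$.

Decomposing $A$ under conjugation by $J$, we write $A=u+\omega v$ with $u,v\in Z$.
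Conjugation by $\omega$ induces an automorphism $z\mapsto\bar z$ of $Z$ of order two, with $\bar J=-J$.
By Lemma \ref{Centralizer}, we have $A^*=u+v\omega$, and therefore
\[ u^2+\eta v^2=\theta+1,\qquad\bar uv+\bar vu=0. \]
If $uv\neq0$, then $v/u$ is anti-invariant, and the first equation shows that $u^2$ is invariant.
If $uv=0$, then $u^2$ and $v^2$ are invariant.
In both cases, one of $u,v$ is invariant and the other is anti-invariant.

Let $Z_+$ be the field of invariants.
Then $Z=Z_+\oplus JZ_+$, and $[Z_+:\F_p(\theta)]=[Z:\F_p(J)]$ is odd.
We have shown that one of the quadratic forms
\[ \alpha^2+\eta\theta\beta^2-(\theta+1)\gamma^2,\qquad\theta\alpha^2+\eta\beta^2-(\theta+1)\gamma^2 \]
is isotropic over $Z_+$.
By Springer's theorem, anisotropic forms remain anisotropic in extensions of odd degree \cite[Theorem VII.2.7]{Lam}.
So one of the two forms is isotropic over $\F_p(\theta)$.
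But, at the place $\theta=-1$, the parts in $\alpha,\beta$ reduce to the anisotropic forms $\pm(\alpha^2-\eta\beta^2)$ over $\F_p$.
For $(\alpha,\beta)\neq(0,0)$, they therefore take non-zero values of even valuation, whereas $(\theta+1)\gamma^2$ is zero or has odd valuation.
This is a contradiction.
\end{proof}

\section{Hermitian forms in four variables}\label{Sec:Four}

In this section, $k=\Fbar$.
For $e\geq1$, let $D_e\subset D$ be the skew field generated by $\F_{p^e}$ and $F$, and put $\pi:=F^e$ and $T:=\pi+\pi^{-1}$.
We have
\[ D_e=\bigoplus_{i=0}^{e-1}\F_{p^e}(\pi)F^i. \]
Its center is $\F_p(\pi)$, and $D$ is the union of the $D_e$.

\subsection{Descent of isotropic vectors}

\begin{lem}\label{Descent}
Let $H_1,\dots,H_r\in\Mat_n(D_e)$ be Hermitian. The following are equivalent:
\begin{enumerate}
\item There is a non-zero $P\in D^n$ with $P^*T^iH_lP=0$ for all $i\geq0$ and all $l$.
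\item There is a non-zero $P\in D_e^n$ with $P^*H_lP=0$ for all $l$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $T$ is central in $D_e$, (ii) implies (i).
Conversely, take $P\in D_{em}^n$ as in (i), and let $U$ be the right $D_{em}$-span of the $T^iP$.
It is totally isotropic for every $H_l$.
It is stable under left multiplication by $T$ and by the central element $\pi^m$, and hence by the field $\F_p(T,\pi^m)=\F_p(\pi)$.
Thus, $\pi U\pi^{-1}=U$.
By uniqueness, the reduced echelon basis of $U$ commutes with $\pi$, so it lies in $D_e^n$.
\end{proof}

\subsection{Encoding polynomial equations}

\begin{prop}\label{Encoding}
From a finite system $\Sigma$ of polynomial equations over $K:=\F_p(T)$, one can compute an integer $e$ and Hermitian matrices $H_1,\dots,H_r\in\Mat_4(D_e)$, with $H_1$ invertible, such that $\Sigma$ is solvable in $K$ if and only if the $H_l$ have a common non-zero isotropic vector in $D_e^4$.
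\end{prop}

\begin{proof}
We treat $T$ as an indeterminate until $e$ has been chosen.
Let $S$ be the set of places $T=\infty,2,-2$.
We call an element of $K$ \textit{integral} if it has no pole in $S$. Put
\[ \nu:=1+(T^2-4)/T^3. \]
It takes the value $1$ on $S$, so it is a local square at these places.
It has odd valuation at $T=0$, so it is not a square in $K(\sqrt{T^2-4})$.

\smallskip
\textit{Step 1: Bounded solutions.}
Homogenize $\Sigma$ with a variable $X_0$, and add the equation $X_0X'=X''^{\,2}-\nu$ in two new variables.
This equation forces $X_0\neq0$.
Conversely, a solution of $\Sigma$ can be scaled to an integral solution of the homogeneous equations with $X_0\neq0$.
By weak approximation, we can then take $X''$ so close to a square root of $\nu$ on $S$ that $X''$ and $X'$ are integral.
Finally, we introduce variables for monomials.
We may therefore assume that $\Sigma$ consists of equations of degree at most two in $X_1,\dots,X_m$, that one of them has degree two, and that $\Sigma$ has an integral solution if it has any.

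\smallskip
\textit{Step 2: Two unknowns.}
For $a\geq1$, put $K_a:=\F_{p^a}(T)$.
Choose $e_1>p^{2m}+p^{2m+1}$ and a generator $\xi$ of the field $\F_{p^{e_1}}$, and put $\xi_i:=\xi^{p^{2i}}$ for $1\leq i\leq m$.
The products $\xi_i\xi_j^p$ are powers of $\xi$ with distinct exponents less than $e_1$.
Hence they are linearly independent over $K$, and so are the $\xi_i$.
Let $\sigma$ be the automorphism of $K_{e_1}/K$ that raises constants to the $p$-th power.
For $y=\sum X_i\xi_i$, we have $y\sigma(y)=\sum X_iX_j\xi_i\xi_j^p$.

Every $K$-linear functional on $K_{e_1}$ has the form $\Tr(c\,\cdot)$.
Thus, both the condition $y\in\sum K\xi_i$ and the equations of $\Sigma$ can be written as
\begin{equation}\label{Traces}
\Tr_{K_{e_1}/K}\bigl(c_l\,y\sigma(y)+d_l\,y+f_l\bigr)=0\qquad(1\leq l\leq e_2)
\end{equation}
in the unknown $y\in K_{e_1}$, with $c_l,d_l,f_l\in K_{e_1}$ and some $c_l\neq0$.
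Adding trivial equations, we arrange that $e_2\equiv1\pmod{e_1}$.

Put $e':=e_1e_2$, so that $K_{e'}=K_{e_1}\otimes_KK_{e_2}$.
Choose a basis $(\beta_l)$ of $\F_{p^{e_2}}$ over $\F_p$, and put
\[ c:=\sum c_l\beta_l\neq0,\qquad d:=\sum d_l\beta_l,\qquad f:=\sum f_l\beta_l. \]
Let $\tau$ be the automorphism of $K_{e'}/K$ that raises constants to the power $p^{e_2}$.
It extends $\sigma$ and generates the Galois group of $K_{e'}/K_{e_2}$.
The equations \eqref{Traces} say that $cy\tau(y)+dy+f$ has trace zero to $K_{e_2}$.
By the additive Hilbert 90, they hold if and only if there is $z\in K_{e'}$ with
\begin{equation}\label{H90}
\tau(z)-z=c\,y\tau(y)+d\,y+f.
\end{equation}
Let $b\geq0$ bound the pole orders of $c,d,f$ on $S$.
The operator $\tau-1$ is obtained from an $\F_p$-linear map of the constant field by extension of scalars to $K$.
Hence, for an integral solution of $\Sigma$, we can choose $z$ with pole orders at most $b$ on $S$.
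Fix $\mu\in K$ with a pole of order greater than $b$ at each place of $S$.

\smallskip
\textit{Step 3: The forms.}
Put $e:=2e'$, and identify $T$ with $\pi+\pi^{-1}\in D_e$.
Let $\zeta$ generate the field $\F_{p^e}$.
Choose $\iota\in\F_{p^e}^\times$ with $\iota^{p^{e'}}=-\iota$, and put $\epsilon:=\iota^2\in\F_{p^{e'}}$ and $G:=F^{e_2}$.
Consider the following equations for $(x,y,z,u)\in D_e^4$:
\begin{align}
x^*ay&=y^*ax\qquad(a=1,\ \zeta,\ F^{e_1}),\label{Ea}\\
x^*az&=z^*ax\qquad(a=1,\ \zeta,\ F^{e'}),\label{Eb}\\
x^*Gz-z^*Gx&=y^*cGy+y^*dGx+x^*fGx,\label{Ec}\\
z^*u&=u^*z,\label{Ed}\\
u^*u&=z^*\nu z+x^*\epsilon\mu^2x.\label{Ee}
\end{align}
Each has the form $P^*QP=0$.
As $\delta:=\pi-\pi^{-1}$ is central and $\delta^*=-\delta$, such an equation is equivalent to the isotropy of $P$ for the two Hermitian matrices $Q+Q^*$ and $\delta(Q-Q^*)$.
These are our $H_2,\dots,H_r$.
For $H_1$, we take the matrix of
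\[ \delta(x^*y-y^*x)+u^*u-z^*\nu z-x^*\epsilon\mu^2x. \]
It is invertible, and the equation it defines follows from the others.

\smallskip
\textit{Step 4: An isotropic vector gives a solution.}
Consider a non-zero solution of \eqref{Ea}--\eqref{Ee}.
Suppose $x=0$.
Then $y=0$ by \eqref{Ec}, and $z\neq0$ by \eqref{Ee}.
Normalizing $z=1$, we find $u^2=\nu$.
In the skew field $\F_{p^e}((F))\supset D_e$, the element $\nu$ has a central square root, because $\nu\in1+\pi\F_p[[\pi]]$.
Hence $u$ equals this root up to sign.
So $u$ lies in the center $\F_p(\pi)=K(\sqrt{T^2-4})$ of $D_e$, contrary to the choice of $\nu$.

We may therefore normalize $x=1$.
By \eqref{Ea}, the element $y$ is fixed by $*$ and commutes with $\zeta$ and $F^{e_1}$.
This means $y\in K_{e_1}$.
Similarly, \eqref{Eb} means $z\in K_{e'}$.
Conjugation by $G$ induces $\tau$, so \eqref{Ec} becomes \eqref{H90}.
Thus, $\Sigma$ is solvable.

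\smallskip
\textit{Step 5: A solution gives an isotropic vector.}
Take an integral solution of $\Sigma$, put $x=1$, and choose $y,z$ as in Step 2.
Then \eqref{Ea}--\eqref{Ec} hold.
The elements
\[ u_1:=\iota,\qquad u_2:=F^{e'}+F^{-e'},\qquad u_3:=\iota(F^{e'}-F^{-e'}) \]
are fixed by $*$, commute with $K_{e'}$, and anticommute pairwise.
Hence $u=\sum\alpha_iu_i$ with $\alpha_i\in K_{e'}$ satisfies \eqref{Ed}, and \eqref{Ee} becomes
\[ \epsilon\alpha_1^2+(T+2)\alpha_2^2-\epsilon(T-2)\alpha_3^2=\epsilon\mu^2+\nu z^2. \]
At the places of $S$, the right side is $\epsilon$ times a non-zero square, by the choice of $\mu$.
At all other places, the left side is a unimodular ternary form, which is isotropic and hence universal.
By the Hasse--Minkowski theorem \cite[Chapter VI]{Lam}, the equation has a solution in $K_{e'}$.
\end{proof}

\section{The key lemma}\label{Sec:Key}

The following lemma is the converse to Proposition \ref{Unirational}.
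It makes no assumption on the degree of the rational curve or on the separability of its coordinates.
We keep the notation of Section \ref{Sec:Bases}.

\begin{lem}\label{Key}
Let $\theta=\theta^*\in R$ have leading term $F^e$ with $e\geq1$.
Let $x\in L^n$ be non-constant.
Then there is a non-zero $P\in R^n$ with the following property.
If $H\in\Mat_n(R)$ is a Hermitian matrix whose entries commute with $\theta$, if $N\geq4n$, and if
\[ \Phi_{\theta^jH}(x)\in\wp(L)\qquad(N<j\leq N+n), \]
then $P^*\theta^iHP=0$ for all $i\geq0$.
\end{lem}

\begin{proof}
Apply Lemma \ref{Basis} to the submodule of $\Lambda/k$ generated by the coordinates of $x$.
We obtain $w=(w_1,\dots,w_\rho)$ and
\[ x=Cw+c,\qquad C\in\Mat_{n\times\rho}(R),\quad c\in k^n. \]
Let $P$ be the last column of $C$.
It is non-zero because the coordinates of $x$ generate the module.
Given $H$ and $N$, put $q:=p^e$ and $M_j:=C^*\theta^jHC$.
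The last diagonal entry of $M_j$ is $P^*\theta^jHP$.

\smallskip
\textit{Step 1: A factorization of $M_j$.}
The involution extends to an anti-isomorphism from $k((F))$ to $k((F^{-1}))$.
The lowest term of $\theta$ is $F^{-e}$.
There is $g=1+g_1F+\cdots\in k[[F]]$ with $g\theta=F^{-e}g$, since this amounts to successive equations $g_i^{1/q}-g_i=a_i$ with $a_i$ determined by the earlier coefficients.
Applying $*$ gives $\theta=g^*F^e(g^*)^{-1}$.

The rows of $gC$ span a left vector space of dimension $m$, with $1\leq m\leq n$, over the complete skew field $\F_q((F))$.
Its intersection with $k[[F]]^\rho$ is the unit ball of a norm, and hence a free $\F_q[[F]]$-module of rank $m$.
Let $X\in\Mat_{m\times\rho}(k[[F]])$ have a basis of this module as its rows, and let $(\xi_{ab})$ be the constant term of $X$.
The rows of $(\xi_{ab})$ are linearly independent over $\F_q$.
Otherwise, a non-trivial $\F_q$-combination of the rows of $X$ would be divisible by $F$ in the module.

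Write $gC=\gamma X$ with $\gamma$ over $\F_q((F))$.
Since $\gamma^*$ commutes with $F^e$, we get
\[ M_j=X^*F^{ej}Q\quad\text{for all }j\geq0,\qquad Q:=\gamma^*(g^*)^{-1}HC. \]
Truncate $X$ and $Q$ to matrices $\tilde X$ over $k[F]$ and $\tilde Q$ over $R$.
We keep the constant term of $X$, and enough further terms that the entries of $M_j-\tilde X^*F^{ej}\tilde Q$ have absolute value at most $q^{-N}$ for $0\leq j\leq N+n$.
Put
\[ y:=\tilde Qw\in\Lambda^m,\qquad U_v:=\max_am_v(y_a),\qquad W_v:=\max_bm_v(w_b). \]
Note that $\sum_vW_v\leq W$, and that $W_v=0$ implies $U_v=0$.
The element $\tilde X_{ab}^*-\xi_{ab}$ has negative degree.
Hence, for $0\leq j\leq N+n$,
\begin{align}
m_v\bigl((M_jw)_b\bigr)&\leq q^jU_v+q^{-N}W_v,\label{Est1}\\
m_v\Bigl((M_jw)_b-\sum_a\xi_{ab}\,y_a^{q^j}\Bigr)&\leq q^jU_v/p+q^{-N}W_v.\label{Est2}
\end{align}

\smallskip
\textit{Step 2: Differentiation.}
Let $N<j\leq N+n$.
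By the hypothesis and \eqref{Change}, there are $z_j\in\Lambda$ and $c_j\in k^\rho$ with
\begin{equation}\label{AS}
z_j^p-z_j=\Phi_{M_j}(w)+w\cdot c_j.
\end{equation}
The right side lies in $L$.
So $z_j$ is separable over $L$, and hence $z_j\in L$.
The coordinates of $(M_j)_+w$ differ from those of $M_jw$ by elements with $m_v\leq W_v$.
By \eqref{Est1}, the right side of \eqref{AS} has $m_v\leq q^jU_v+2W_v$.
Thus, $m_v(z_j)\leq(q^jU_v+2W_v)/p$.

Differentiation creates no poles and raises pole orders by at most one.
Since $W_v\geq1$ at every pole, we obtain
\[ m_v(z_j')\leq q^jU_v/p+2W_v,\qquad m_v(w_b')\leq2W_v. \]
The coordinates of $(M_j)_+w$ are $p$-th powers in $L$.
Therefore, the derivative of \eqref{AS} is
\[ -z_j'=w'\cdot\bigl((M_j)_+w+(M_j)_0w+c_j\bigr). \]
Put $f_a:=\sum_b\xi_{ab}w_b'$.
Combining the last equation with \eqref{Est2} gives
\begin{equation}\label{Est3}
m_v\Bigl(\sum_af_a\,y_a^{q^j}\Bigr)\leq q^jU_v/p+3W_v.
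\end{equation}

\smallskip
\textit{Step 3: The Moore determinant.}
Taking $q^j$-th roots in \eqref{Est3}, we obtain the linear system
\[ \sum_{a=1}^mf_a^{\,q^{-j}}y_a=r_j,\qquad m_v(r_j)\leq U_v/p+q^{-N}W_v\qquad(N<j\leq N+m). \]
The $f_a$ are linearly independent over $\F_q$, by Step 1 and Lemma \ref{Basis} (i).
Hence their Moore determinant $\det(f_a^{\,q^i})_{0\leq i<m,\,1\leq a\leq m}$ is non-zero; see \cite[Section 1.3]{Goss}.
Up to sign, the determinant $\Delta$ of our system is its $q^{N+m}$-th root, so $\Delta\neq0$.

We have $m_v(f_a)\leq2W_v$ and $\sum_{j>N}2q^{-j}\leq q^{-N}$.
Thus, $\Delta$ and all minors of the system have valuation at least $-q^{-N}W_v$.
Cramer's rule gives
\[ -v(y_a)\leq v(\Delta)+2q^{-N}W_v+U_v/p. \]
The right side is non-negative, so it also bounds $U_v$.
Summing over $v$, and using $\sum_vv(\Delta)=0$ and $p\geq3$, we find
\begin{equation}\label{Small}
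\sum_vU_v\leq3q^{-N}W.
\end{equation}

\smallskip
\textit{Step 4: Conclusion.}
Let $0\leq i\leq2n$.
By Lemma \ref{Basis} (ii), \eqref{Est1}, and \eqref{Small},
\[ |P^*\theta^iHP|\,W/n^2\leq h\bigl((M_iw)_\rho\bigr)\leq4q^{i-N}W. \]
Since $q^{N-i}\geq9^n>4n^2$, we have $|P^*\theta^iHP|<1$.
By \eqref{Discrete}, this element vanishes.
It follows that the right $D$-span of $P,\theta P,\dots,\theta^{n-1}P$ is totally isotropic for $H$.
As $D^n$ has dimension $n$, this span contains $\theta^iP$ for all $i\geq0$.
This proves the lemma.
\end{proof}

\section{Proof of the main theorems}\label{Sec:Proofs}

We first combine the two directions into one criterion.

\begin{thm}\label{Criterion}
Let $\theta=\theta^*\in R$ have leading term $F^e$ with $e\geq1$.
Let $H_1,\dots,H_r\in\Mat_n(R)$ be Hermitian matrices whose entries commute with $\theta$.
Let $Y\to\A^n$ be the covering attached to the matrices
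\[ \theta^jH_l\qquad\bigl(1\leq l\leq r,\quad(3+l)n<j\leq(4+l)n\bigr). \]
Assume that every non-trivial $\F_p$-linear combination of these matrices is invertible over $D$.
Then $Y$ is a smooth integral affine variety, and the following are equivalent:
\begin{enumerate}
\item $Y$ is purely inseparably unirational.
\item $Y$ contains a rational curve.
\item There is a non-zero $P\in D^n$ with $P^*\theta^iH_lP=0$ for all $i\geq0$ and all $l$.
\end{enumerate}
\end{thm}

\begin{proof}
Integrality and (iii) $\Rightarrow$ (i) follow from Proposition \ref{Unirational}.
The implication (i) $\Rightarrow$ (ii) is clear.
Since $Y\to\A^n$ is finite, a rational curve on $Y$ gives a non-constant $x\in L^n$.
The vector $P$ in Lemma \ref{Key} does not depend on $H$ or $N$.
Applying the lemma to each $H_l$, with $N=(3+l)n$, gives (ii) $\Rightarrow$ (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
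With $\theta$ and $H$ as in \eqref{Data}, let $Y_s:=Y(\theta^9H,\theta^{10}H)$.
Explicitly, $Y_s\subset\A^4$ is the surface
\begin{equation}\label{Family}
z_j^p-z_j=\Phi_{\theta^j}(x_1)-\Phi_{\theta^j(\theta+1)}(x_2)\qquad(j=9,10).
\end{equation}
Theorem \ref{Criterion} applies with $n=2$, $r=1$, and $e=6$.
By Proposition \ref{Binary}, the surface $Y_s$ is purely inseparably unirational if $s\in\Fbar$, and it contains no rational curve if $s$ is transcendental over $\F_p$.

The coefficients of \eqref{Family} lie in $\F_p[s^{1/p^a}]$ for some $a$.
So the $Y_s$ form a family $\mathscr Y$ over the affine line with coordinate $s^{1/p^a}$.
By resolution of surface singularities, its geometric generic fiber is an open subset of a smooth projective surface $X$.
Every rational curve on $X$ is a component of the boundary, so there are only finitely many.

The surface $X$ and the open immersion are defined over a finite extension of $\Fbar(s^{1/p^a})$.
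They spread out to a smooth projective family $\mathscr X\to B$ with connected fibers, over a smooth connected curve $B$, that contains $\mathscr Y_B$ as an open subset.
Each closed fiber of $\mathscr X$ is birational to some $Y_s$ with $s\in\Fbar$.
This proves both assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Unbounded}]
A uniruled surface contains a topologically non-rigid rational curve; see \cite[Section 3]{IIL}.
The non-constant morphisms of degree at most $d$ from $\P^1$ to the fibers of $\mathscr X$ whose images meet $\mathscr Y_B$ form a scheme of finite type over $B$.
Its image in $B$ is constructible and misses the generic point, so it is finite.
A topologically non-rigid rational curve on $\mathscr X_b$ deforms to a rational curve of the same degree that meets $\mathscr Y_b$.
The assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Let $e$ and $H_1,\dots,H_r$ be as in Proposition \ref{Encoding}, and put $\theta:=T=F^e+F^{-e}$.
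After multiplying by a non-zero element of $\F_p[T]$, we may assume that the $H_l$ have entries in $R$.
Choose $a\geq1$ such that all entries of all $\theta^{-a}H_1^{-1}H_l$ have absolute value less than $1$.
Put $G_l:=H_l+\theta^aH_1$.
The $G_l$ have the same common isotropic vectors in $D_e^4$ as the $H_l$.

We check the assumption of Theorem \ref{Criterion} for $G_1,\dots,G_r$.
A non-trivial combination has the form $\sum_lb_lG_l$, where the $b_l\in\F_p[\theta]$ involve disjoint sets of exponents.
Thus, $b:=\sum b_l$ satisfies $|b|=\max|b_l|>0$, and
\[ \sum_lb_lG_l=b\,\theta^aH_1\Bigl(1+\sum_lb^{-1}b_l\,\theta^{-a}H_1^{-1}H_l\Bigr). \]
The last factor is invertible, since it differs from $1$ by a matrix with entries of absolute value less than $1$.

Let $Y_\Sigma$ be the covering of $\A^4$ that Theorem \ref{Criterion} attaches to the $G_l$.
Its equations have coefficients in $\F_{p^e}$ and can be computed from $\Sigma$.
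Assertions (i) and (ii) follow from Theorem \ref{Criterion}, Lemma \ref{Descent}, and Proposition \ref{Encoding}.

Pheidas proved that, for odd $p$, no algorithm decides whether a system of polynomial equations over $\F_p(T)$ has a solution in $\F_p(T)$ \cite{Pheidas}.
A projective closure of $Y_\Sigma$ is unirational, rationally connected, and uniruled in case (i), and it has none of these properties in case (ii).
Hence each of them is undecidable.
\end{proof}

\section{Examples}\label{Sec:Examples}

\subsection{Rational curves on a closed fiber}
For the simplest member of the family \eqref{Family}, an isotropic vector can be written down directly.

\begin{ex}
Let $s=0$, so that $\theta+1=F^6+3+F^{-6}$.
Put $\alpha:=(\sqrt5+1)/2$ and $\beta:=(\sqrt5-1)/2$ in $\F_{p^2}$.
Then $\alpha\beta=1$ and $\alpha^2+\beta^2=3$.
Hence $A:=\alpha+\beta F^6$ commutes with $\theta$ and satisfies $A^*A=\theta+1$.
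By the proof of Proposition \ref{Unirational}, the preimage in $Y_0$ of the plane curve
\[ x_1=\alpha x_2+\beta x_2^{p^6}+\lambda \]
is a rational curve for general $\lambda\in k$.
\end{ex}

\subsection{Surfaces governed by a conic}
Theorem \ref{Criterion} also settles unirationality for explicit surfaces over the prime field.

\begin{ex}
Let $k=\Fbar$ and $\theta=T=F+F^{-1}$.
For $0\neq\nu\in\F_p[T]$, put $H:=\diag(1,-\nu)$ and $Y:=Y(T^9H,T^{10}H)$.
We have $D_1=\F_p(T,\sqrt{T^2-4})$.
By Theorem \ref{Criterion} and Lemma \ref{Descent}, the surface $Y$ is unirational if the conic
\[ \alpha^2-(T^2-4)\beta^2=\nu \]
has a point over $\F_p(T)$, and it contains no rational curve otherwise.
For $\nu=-1$, reduction at $T=2$ shows that the first case occurs exactly when $p\equiv1\pmod4$.
\end{ex}

\begin{thebibliography}{99}

\bibitem{Church}
B.~Church, \textit{Obstructions to unirationality for product-quotient surfaces over $\Fbar$}, arXiv:2508.14876.

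\bibitem{GV}
G.~van der Geer and M.~van der Vlugt, \textit{Reed--Muller codes and supersingular curves. I}, Compositio Math.\ \textbf{84} (1992), 333--367.

\bibitem{Goss}
D.~Goss, \textit{Basic structures of function field arithmetic}, Springer, 1996.

\bibitem{IIL}
K.~Ito, T.~Ito, and C.~Liedtke, \textit{Deformations of rational curves in positive characteristic}, J.\ Reine Angew.\ Math.\ \textbf{769} (2020), 55--86.

\bibitem{Kollar}
J.~Koll\'ar, \textit{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Lam}
T.~Y.~Lam, \textit{Introduction to quadratic forms over fields}, Amer.\ Math.\ Soc., 2005.

\bibitem{Mahler}
K.~Mahler, \textit{An analogue to Minkowski's geometry of numbers in a field of series}, Ann.\ of Math.\ \textbf{42} (1941), 488--522.

\bibitem{MP}
V.~K.~Murty and V.~M.~Patankar, \textit{Splitting of abelian varieties}, Int.\ Math.\ Res.\ Not.\ (2008), no.~12.

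\bibitem{Pheidas}
T.~Pheidas, \textit{Hilbert's tenth problem for fields of rational functions over finite fields}, Invent.\ Math.\ \textbf{103} (1991), 1--8.

\bibitem{Shioda74}
T.~Shioda, \textit{An example of unirational surfaces in characteristic $p$}, Math.\ Ann.\ \textbf{211} (1974), 233--236.

\bibitem{Shioda77}
T.~Shioda, \textit{Some results on unirationality of algebraic surfaces}, Math.\ Ann.\ \textbf{230} (1977), 153--168.

\bibitem{Takeuchi}
D.~Takeuchi, \textit{Quadratic $\ell$-adic sheaf and its Heisenberg group}, arXiv:2305.15164.

\bibitem{Zou}
H.~Zou, \textit{Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115.

\end{thebibliography}

\end{document}
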